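\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem*{theorem*}{Theorem \ref{thm:main}}
\newtheorem*{theorem**}{Theorem \ref{thm:ac}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
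\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Banach's problem for the hyperfinite II$_1$ factor]{Banach's problem for the hyperfinite II$_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Banach's problem asks for a dynamical system in which the orbit of one function is an orthonormal basis modulo the constants. We solve this problem for the hyperfinite II$_1$ factor, with a basis consisting of self-adjoint unitaries, and we determine all absolutely continuous spectra of automorphisms of this factor.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

One of the oldest questions in ergodic theory goes back to Banach (see \cite{U1960,KT2006}). For probability spaces it reads as follows.

\begin{prob}[Banach] \label{prob:banach}
Is there an invertible measure-preserving transformation $T$ and a function $f$ such that the functions $f \circ T^k$, $k \in \bZ$, together with the constant $1$, form an orthonormal basis of $L^2$?
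\end{prob}

Such a transformation is said to have \emph{simple Lebesgue spectrum}. The familiar systems with Lebesgue spectrum, such as Bernoulli shifts and ergodic toral automorphisms, need infinitely many orbits to span $L^2$. Mathew and Nadkarni \cite{MN1984} found a transformation whose spectrum has a Lebesgue component of multiplicity two, and Guenais \cite{G1999} related the problem to flat polynomials. We understand that a solution of Problem \ref{prob:banach} by a smooth transformation of the three-torus was announced in 2026. We have not seen its proof, and we make no claim here about the commutative case.

II$_1$ factors have a basis problem of their own. In 1967 Kadison asked whether the $L^2$-space of such a factor has an orthonormal basis of unitaries (see \cite[Problem 13]{Ge2003}). After De and Mukherjee \cite{DM2023} had obtained uniformly bounded bases, He, Tang and Zhang \cite{HTZ2026} proved the next result, and He, Tang, Xu and Zhang \cite{HTXZ2026} removed the separability assumption. By a \emph{symmetry} we mean a self-adjoint unitary.

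\begin{thm}[He--Tang--Zhang] \label{thm:htz}
Let $\M$ be a separable II$_1$ factor. Then $L^2(\M)$ has an orthonormal basis consisting of symmetries in $\M$.
\end{thm}

This basis is chosen one vector at a time, and no dynamics is involved. Banach's problem for a II$_1$ factor asks instead for a basis generated from one vector by an automorphism. Some factors have no ergodic automorphism at all, so the natural place to ask is the hyperfinite II$_1$ factor $\R$.

The closest earlier result that we know is due to Mukherjee \cite{M2013}, who constructed MASAs in $\R$ with the bimodule structure that $L(\bZ)$ would have in the crossed product by a system with simple Lebesgue spectrum. That construction does not provide an automorphism. We have not found the question for automorphisms stated explicitly in the literature, and we know of no earlier automorphism of a II$_1$ factor with pure Lebesgue spectrum of finite multiplicity. One cannot obtain a solution by extending a commutative solution to $\R$, since the abelian subalgebra would already use up all of the spectrum.

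Our main result solves Banach's problem for $\R$, and does so with a basis of the kind that Kadison asked for.

\begin{thm} \label{thm:main}
There is an automorphism $\theta$ of $\R$ and a symmetry $U \in \R$ such that
\[
\{1\} \cup \{ \theta^k(U) \mid k \in \bZ \}
\]
is an orthonormal basis of $L^2(\R)$. In particular, $\theta$ has simple Lebesgue spectrum.
\end{thm}

The same method produces a flow on $\R$ with simple Lebesgue spectrum (Theorem \ref{thm:flow}), and it identifies every absolutely continuous spectrum that can occur. Write $\bT = \bR/\bZ$ and $L^2_0(\R) = L^2(\R) \ominus \bC 1$. We will say that a Borel subset of $\bT$ or $\bR$ is \emph{thick} if it meets every non-empty open set in a set of positive Lebesgue measure.

\begin{thm} \label{thm:ac}
Let $V$ be a unitary operator on a non-zero separable Hilbert space, with absolutely continuous spectrum and multiplicity function $m : \bT \to \{0,1,\ldots,\infty\}$. Then $V$ is unitarily equivalent to the operator induced on $L^2_0(\R)$ by an automorphism of $\R$ if and only if $m(-s) = m(s)$ almost everywhere and the set $\{m > 0\}$ is thick.
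\end{thm}

The paper is arranged as follows. Section \ref{sec:preliminaries} contains notation and two elementary lemmas. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Flows and Theorem \ref{thm:ac} are treated in Section \ref{sec:ac}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries} \label{sec:preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Automorphisms and wandering symmetries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $\tau$ for the trace on $\R$, and we put $\langle x,y \rangle = \tau(y^*x)$ and $\chi(s) = \exp(2\pi i s)$. For a density $g$ on $\bT$ or $\bR$ we put $\widehat{g}(k) = \int \chi(ks) g(s)\, ds$. Lebesgue measure is denoted by $\operatorname{Leb}$, and subalgebras are unital.

We use the following standard facts about $\R$ (see \cite[Chapter XIV]{T2003}).
\begin{itemize}
\item The group $\Aut(\R)$ is a Polish group for pointwise convergence in the $2$-norm, and the inner automorphisms are dense in it.
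\item If $\M_n \subset \R$ is a matrix subalgebra, then $\R = \M_n \otimes (\M_n' \cap \R)$ and $\M_n' \cap \R \cong \R$.
\item Finite and countable tensor powers of $\R$ are isomorphic to $\R$.
\end{itemize}

\begin{defn}
A symmetry $U \in \R$ is \emph{wandering} for $\theta \in \Aut(\R)$ if $\tau(U) = 0$ and $\tau(\theta^k(U)U) = 0$ for all $k \neq 0$. We let $\W$ denote the set of all such pairs $(\theta,U)$, and we let $\K(\theta,U) \subset L^2_0(\R)$ denote the closed span of the orthonormal sequence $(\theta^k(U))_{k \in \bZ}$.
\end{defn}

The symmetries form a complete separable metric space in the $2$-norm, and the conditions defining $\W$ are closed. Hence $\W$ is a Polish space. It is non-empty, as one sees by taking the shift on $\bigotimes_{\bZ} \M_2$ and a symmetry of trace zero in one tensor factor.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Matrix models}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

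Conjugation by a diagonal unitary fixes every diagonal matrix. We will therefore need matrix approximations in which the elements of interest have scalar diagonal.

\begin{lem} \label{lem:model}
Let $\theta \in \Aut(\R)$, let $F$ be a finite set of contractions in $\R$, let $L \geq 1$ and let $\eta > 0$. There is a matrix subalgebra $\M_n \subset \R$ with a system of matrix units, a diagonal unitary $u \in \M_n$, and contractions $y^\circ \in \M_n$ for $y \in F$, such that
\[
\| \theta^k(y) - u^k y^\circ u^{-k} \|_2 < \eta, \quad |k| \leq L,
\]
and every diagonal entry of $y^\circ$ is equal to $\tau(y)$. If $y$ is self-adjoint, then so is $y^\circ$.
\end{lem}

\begin{proof}
Write $\R$ as the closure of an increasing sequence of matrix algebras. The unitaries of finite order in their union are dense in the unitary group of $\R$. Hence there is a matrix subalgebra $\M_m$ and a unitary $u_0 \in \M_m$ of finite order $q$ such that the displayed inequality holds for $u_0$, with $y^\circ$ the conditional expectation of $y$ onto $\M_m$.

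Enlarge $\M_m$ to a subalgebra $\M_n = \M_m \otimes \M_q \otimes \M_m$ of $\R$. Choose orthonormal bases $(\xi_j)_{j \in \bZ/m}$ of $\bC^m$ and $(\zeta_b)_{b \in \bZ/q}$ of $\bC^q$ with $u_0 \xi_j = \chi(b_j/q) \xi_j$. Let $w \zeta_b = \chi(b/q) \zeta_b$, and let $u = u_0 \otimes w \otimes 1$. Then $u$ and $u_0$ implement the same automorphism of the first tensor factor. The vectors
\begin{equation} \label{eq:bell}
\frac{1}{\sqrt{m}} \sum_{j \in \bZ/m} \chi(jp/m)\, \xi_j \otimes \zeta_{c - b_j} \otimes \xi_{j + p'}, \quad c \in \bZ/q, \quad p,p' \in \bZ/m,
\end{equation}
form an orthonormal basis of eigenvectors for $u$. In each of them, different summands have orthogonal third components. Therefore, in this basis, every diagonal entry of $z \otimes 1 \otimes 1$ is equal to $\tau(z)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Equidistribution}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

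The next lemma is an instance of Weyl's criterion.

\begin{lem} \label{lem:weyl}
Let $P_1,\ldots,P_m$ be real polynomials on $\bR^d$, no non-trivial linear combination of which is constant. Let $Q \geq 1$ be an integer, and let $f_r \in L^1(\bR^d)$ for $r \in (\bZ/Q)^m$. If $r_K(y) = ( \lfloor K P_j(y) \rfloor \bmod Q )_{j=1}^m$, then
\[
\lim_{K \to \infty} \int f_{r_K(y)}(y)\, dy = Q^{-m} \sum_r \int f_r(y)\, dy.
\]
\end{lem}

\begin{proof}
Let $f \in L^1(\bR^d)$ be non-negative, and push $f\, dy$ forward to $\bT^m$ by $y \mapsto (KP_j(y)/Q)_j$. A non-trivial Fourier coefficient of the image has the form $\int \chi(KP/Q) f\, dy$, where $P$ is a non-constant polynomial. The gradient of $P$ is non-zero almost everywhere, so the image of $f\, dy$ under $P$ is absolutely continuous. Hence the coefficient tends to $0$ by the Riemann--Lebesgue lemma.

It follows that the measures on $\bT^m$ converge weakly to $\int f$ times Haar measure. In particular, the integral of $f$ over $\{r_K = r\}$ tends to $Q^{-m} \int f$. The result follows by linearity.
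\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main Result} \label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Outline of the proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We will show that $\K(\theta,U) = L^2_0(\R)$ for a generic pair in $\W$. The task is to perturb a given pair so that the orbit of $U$ nearly spans a given element $x$.

By Lemma \ref{lem:model}, we can replace $\theta$ by conjugation with a unitary $\diag(\chi(\lambda_1),\ldots,\chi(\lambda_n))$. The matrix unit $E_{ij}$ then has frequency $\lambda_i - \lambda_j$. If the frequencies are distinct, then the orbit of a matrix with non-zero off-diagonal entries spans all off-diagonal matrices, but the spectrum is discrete. If we make $\lambda$ random, then the spectrum becomes continuous, but different frequencies overlap. These two requirements are reconciled in three stages.
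\begin{enumerate}
\item We choose the law of $\lambda$ so that the frequencies lie in pairwise disjoint sets, while their total density remains nearly constant.
\item We turn the resulting nearly wandering contraction into an exactly wandering symmetry.
\item We apply the Baire category theorem.
\end{enumerate}
Working with periodic approximations follows Anosov and Katok \cite{AK1970}. The first stage is a version of the counting of complete subgraphs in a quasi-random graph \cite{CGW1989}, with quadratic phases supplying the randomness.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Separating the frequencies} \label{sec:separation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

With Section \ref{sec:ac} in mind, we let $\Gamma$ denote either $\bT$ or $\bR$, and we write $|s|$ for the distance from $s \in \Gamma$ to $0$. The letter $e$ will range over the $N = n(n-1)$ ordered pairs $(i,j)$ of distinct indices. For $e = (i,j)$ we put $\bar e = (j,i)$ and $\ell_e(\lambda) = \lambda_i - \lambda_j$.

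If $\rho$ is a probability density on $\Gamma^n$, then the density $g_e(s)$ of $\ell_e$ is obtained by substituting $\lambda_i = \lambda_j + s$ in $\rho$ and integrating over the remaining variables. Note that $g_{\bar e}(-s) = g_e(s)$. Given weights $w_e = w_{\bar e} > 0$, we call the even function
\[
G = \sum_e w_e g_e
\]
the \emph{total density} of $\rho$. For a density $\rho'$ we write $g'_e$ and $G'$, and so on.

\begin{prop} \label{prop:separation}
Let $\rho$ be a bounded, compactly supported Borel probability density on $\Gamma^n$, let $\Sigma = \{G > 0\}$, and let $\eta > 0$. There is a bounded probability density $\rho'$, vanishing wherever $\rho$ does, and there are pairwise disjoint Borel sets $\Omega_e \subset \Sigma$, such that
\begin{enumerate}
\item $g'_e = 0$ almost everywhere outside $\Omega_e$,
\item $G' \leq G + \eta$ almost everywhere, and
\item $\operatorname{Leb}(\Omega_e) \leq \int_\Sigma w_e g_e / G\, ds + \eta$.
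\end{enumerate}
\end{prop}

\begin{proof}
Let $q_e = w_e g_e/G$ on $\Sigma$ and $q_e = 0$ elsewhere. Fix an integer $Q > N$, and put
\[
k_e(s) = \lfloor (Q - N) q_e(s) \rfloor + 1.
\]
Then $\sum_e k_e(s) \leq Q$ and $k_{\bar e}(-s) = k_e(s)$. Hence for $s \neq -s$ we can choose pairwise disjoint sets $I_e(s) \subset \bZ/Q$ of cardinality $k_e(s)$, depending measurably on $s$, such that $I_{\bar e}(-s) = I_e(s)$. For example, take consecutive blocks in a fixed order on one half of $\Gamma$ and reflect. We ignore the points with $s = -s$.

For $K \geq 1$, let $r_K(s) = \lfloor K |s|^2 \rfloor \bmod Q$, and define
\[
\Omega_e = \{ s \in \Sigma \mid r_K(s) \in I_e(s) \}, \qquad
h_e(s) =
\begin{cases}
Q / k_e(s) & r_K(s) \in I_e(s), \\
0 & \text{otherwise}.
\end{cases}
\]
The sets $\Omega_e$ are pairwise disjoint, $0 \leq h_e \leq Q$, and $h_{\bar e} \circ \ell_{\bar e} = h_e \circ \ell_e$. By Lemma \ref{lem:weyl} applied to the polynomial $s^2$,
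\begin{equation} \label{eq:one-variable}
\int h_e g_e\, ds \to 1
\quad \text{and} \quad
\operatorname{Leb}(\Omega_e) \to \int_\Sigma \frac{k_e}{Q}\, ds \leq \int_\Sigma q_e\, ds + \frac{\operatorname{Leb}(\Sigma)}{Q}
\end{equation}
as $K \to \infty$.

Consider the function
\[
\rho_K(\lambda) = \rho(\lambda) \prod_{i < j} h_{ij}(\lambda_i - \lambda_j).
\]
The image of $\rho_K\, d\lambda$ under $\ell_e$ has density $h_e \gamma_e$, where $\gamma_e(s)$ is the integral over $\{\ell_e = s\}$ of the same expression with the factor belonging to $\{e,\bar e\}$ omitted. We claim that
\begin{equation} \label{eq:claim}
\lim_{K \to \infty} \gamma_e(s) = g_e(s), \quad s \neq -s.
\end{equation}

To see this, we may suppose that $e = (1,2)$, and we use $\lambda_2,\ldots,\lambda_n$ as real coordinates. Up to a null set, the domain of integration is a finite union of open sets on which the functions $|\lambda_i - \lambda_j|^2$, for $i < j$ and $(i,j) \neq (1,2)$, are the polynomials
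\[
(\lambda_2 - \lambda_k + s + m_{1k})^2, \qquad (\lambda_2 - \lambda_k + m_{2k})^2, \qquad (\lambda_k - \lambda_l + m_{kl})^2,
\]
where $3 \leq k < l$ in the last family and $k \geq 3$ in the first two. Here the $m_{ij}$ are integers. If $\Gamma = \bR$, they are all zero. If $\Gamma = \bT$, we regard $s$ as a real number, which is not an integer.

Suppose that a linear combination of these polynomials, with coefficients $a_k$, $b_k$ and $c_{kl}$ respectively, is constant. The coefficient of $\lambda_k \lambda_l$ gives $c_{kl} = 0$. The coefficient of $\lambda_2 \lambda_k$ gives $a_k + b_k = 0$. The coefficient of $\lambda_k$ now gives $a_k (s + m_{1k} - m_{2k}) = 0$, so $a_k = b_k = 0$.

Thus Lemma \ref{lem:weyl} applies on each of these open sets. It shows that in the limit each factor $h_{ij}$ may be replaced by its average over the $Q$ possible values of $r_K$. Each of these averages is $1$, which proves (\ref{eq:claim}).

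Since $\gamma_e \leq Q^N g_e$, dominated convergence gives $\|\gamma_e - g_e\|_1 \to 0$. Together with (\ref{eq:one-variable}), this shows that $\int \rho_K \to 1$. Fix $\delta > 0$ and let $B_e = \{ \gamma_e > g_e + \delta \}$. Then $\operatorname{Leb}(B_e) \to 0$, so
\[
\int_{\{\ell_e \in B_e\}} \rho_K\, d\lambda \leq Q^{N+1} \int_{B_e} g_e\, ds \to 0.
\]
Let $\rho'$ be equal to $c_K \rho_K$ on the set where $\ell_e \notin B_e$ for every $e$, and to $0$ elsewhere. Here $c_K$ is the normalizing constant, and $c_K \to 1$.

By construction, $g'_e \leq c_K h_e (g_e + \delta)$, and $g'_e$ vanishes outside $\Sigma$. This gives (1). Since $k_e \geq (Q-N) q_e$, almost everywhere on $\Omega_e$ we have
\[
G' = w_e g'_e \leq c_K \Big( \frac{Q}{Q - N}\, G + \delta Q w_e \Big),
\]
while $G' = 0$ almost everywhere outside the union of the $\Omega_e$. The function $G$ is bounded and $\Sigma$ has finite measure. Hence (2) and (3) hold if we choose $Q$ large, then $\delta$ small, and then $K$ large.
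\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Constructing a wandering symmetry}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{prop} \label{prop:density}
Let $(\theta,U) \in \W$, let $F \subset \R$ be a finite set of contractions, let $x \in \R$ be a contraction with $\tau(x) = 0$, and let $0 < \eps < 1/4$. There is $(\theta',U') \in \W$ such that $\|U' - U\|_2 \leq 7\sqrt{\eps}$,
\[
\| \theta'(y) - \theta(y) \|_2 \leq 22 \sqrt{\eps}, \quad y \in F,
\]
and $\dist(x, \K(\theta',U')) \leq 4 \sqrt{\eps}$.
\end{prop}

\begin{proof}
We may assume that $U,x \in F$. Let $\varphi$ be a continuous even probability density on $\bT$ supported in $[-\eps,\eps]$, and let $\psi = \varphi * \varphi$. The Fourier coefficients of $\psi$ lie in $[0,1]$ and are summable. Choose $L \geq 1$ with $\sum_{|k| > L} \widehat{\psi}(k) < \eps/2$, and let $\eta = \eps/(8(2L+1))$.

Apply Lemma \ref{lem:model} to obtain $\M_n$, the elements $y^\circ$, and a unitary $u = \diag(\chi(a_1),\ldots,\chi(a_n))$. Both $U^\circ$ and $x^\circ$ have zero diagonal. Choose a self-adjoint contraction $Y \in \M_n$ with $\|Y - U^\circ\| < \eta$, with zero diagonal, and with every off-diagonal entry $Y_e$ non-zero. Put $w_e = |Y_e|^2/n$. Since $U$ is wandering,
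\begin{equation} \label{eq:nearly-wandering}
| \tau(u^k Y u^{-k} Y) - \delta_{k,0} | \leq 4 \eta, \quad |k| \leq L.
\end{equation}

Let $\rho(\lambda) = \prod_i \varphi(\lambda_i - a_i)$. Then $g_{ij}(s) = \psi(s - a_i + a_j)$, so the total density of $\rho$ satisfies
\[
\widehat{G}(k) = \tau(u^k Y u^{-k} Y)\, \widehat{\psi}(k).
\]
By (\ref{eq:nearly-wandering}) and the choice of $L$ and $\eta$, we have $|G - 1| \leq \eps$ on $\bT$. Proposition \ref{prop:separation} now provides a density $\rho'$ and pairwise disjoint sets $\Omega_e$ carrying the densities $g'_e$, such that
\begin{equation} \label{eq:separated}
G' \leq 1 + 2\eps \quad \text{and} \quad \operatorname{Leb}(\Omega_e) \leq (1 + 2\eps) w_e.
\end{equation}
For the second inequality we have used that $\int w_e g_e/G \leq w_e/(1-\eps)$, that $1/(1-\eps) < 1 + 2\eps$, and that each $w_e$ is positive.

Let $a = \|Y\|_2^2$. Then $a = \int G' = \int G \geq 1 - \eps$, so by (\ref{eq:separated})
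\[
\kappa = 1 + \frac{a - G'}{3\eps}
\]
is an even probability density on $\bT$. Let $t = 3\eps/(1 + 3\eps)$. Since $t = 3\eps(1-t)$,
\begin{equation} \label{eq:cancel}
(1 - t) \widehat{G'}(k) + t\, \widehat{\kappa}(k) = 0, \quad k \neq 0.
\end{equation}

We now define $\theta'$ and $U'$. Write
\[
\R = \M_n \otimes \R_1 \otimes \R_2, \qquad \R_2 = \bigotimes_{k \in \bZ} \C_k,
\]
where $\R_1$ and the $\C_k$ are copies of $\R$, and let $\beta$ be the shift on $\R_2$. Choose a projection $P \in \R_1$ with $\tau(P) = t$. All distributions in a corner will be taken with respect to its normalized trace.

In $P^\perp \R_1 P^\perp$, choose commuting unitaries $z_1,\ldots,z_n$ with the joint distribution of $\chi(\lambda_1),\ldots,\chi(\lambda_n)$ under $\rho'$. Write $P \R_1 P$ as the $2 \times 2$ matrices over a II$_1$ factor, choose a unitary $z$ in that factor with the distribution of $\chi(s)$ under $\kappa$, and let
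\[
v = \begin{pmatrix} z & 0 \\ 0 & 1 \end{pmatrix}
\quad \text{and} \quad
Z = \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix}.
\]
Then $\tau(Z) = 0$ and, because $\kappa$ is even, $\tau(v^k Z v^{-k} Z) = t\, \widehat{\kappa}(k)$.

Next, write $Y = \sum_j y_j Q_j$ with spectral projections $Q_j$ and eigenvalues $y_j \in [-1,1]$. Choose symmetries $S_j \in \C_0$ with $\tau(S_j) = y_j$. Then $X = \sum_j Q_j \otimes 1 \otimes S_j$ is a symmetry that commutes with $P$, and its conditional expectation onto $\M_n \otimes \R_1$ is $Y$. Define
\[
u' = \sum_i E_{ii} \otimes z_i + 1 \otimes v, \qquad \theta' = \Ad(u') \otimes \beta, \qquad U' = X P^\perp + Z.
\]
Here $u'$ is a unitary in $\M_n \otimes \R_1$ commuting with $P$, and $U'$ is a symmetry of trace zero.

We first show that $U'$ is wandering. For $k \neq 0$, the elements $XP^\perp$ and $\theta'^k(XP^\perp)$ lie in $\M_n \otimes \R_1 \otimes \C_0$ and $\M_n \otimes \R_1 \otimes \C_k$ respectively. Hence the trace of their product is unchanged when each is replaced by its conditional expectation onto $\M_n \otimes \R_1$. The expectation of $\theta'^k(XP^\perp)$ is
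\begin{equation} \label{eq:expectation}
\sum_{i \neq j} Y_{ij} E_{ij} \otimes z_i^k z_j^{-k}, \quad k \in \bZ.
\end{equation}
Therefore, by (\ref{eq:cancel}),
\[
\tau(\theta'^k(U') U') = (1-t) \sum_e w_e \widehat{g'_e}(k) + t\, \widehat{\kappa}(k) = 0, \quad k \neq 0.
\]
Thus $(\theta',U') \in \W$.

We next compare the two pairs. Since $\|X - Y\|_2^2 = 1 - a \leq \eps$,
\[
\|U' - U\|_2 \leq \|U' - X\|_2 + \|X - Y\|_2 + \|Y - U\|_2 \leq 2\sqrt{t} + \sqrt{\eps} + 2\eta \leq 7 \sqrt{\eps}.
\]
The density $\rho'$ vanishes unless $|\lambda_i - a_i| \leq \eps$ for all $i$, so
\[
\|u' - u\|_2 \leq 2\pi\eps + 2\sqrt{t} \leq 10\sqrt{\eps}.
\]
For $y \in F$ we have $\theta'(y^\circ) = u' y^\circ u'^*$, and hence
\[
\|\theta'(y) - \theta(y)\|_2 \leq 2\eta + 2\|u' - u\|_2 \leq 22\sqrt{\eps}.
\]

It remains to estimate the distance from $x$ to $\K(\theta',U')$. The elements $v^k Z v^{-k}$ belong to $\R_1$ and have trace zero, so they are orthogonal to $x^\circ \in \M_n$. Hence (\ref{eq:expectation}) gives
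\[
\langle \theta'^k(U'), x^\circ \rangle = (1-t) \int_{\bT} \chi(ks) \sum_e \frac{Y_e \overline{x^\circ_e}}{n}\, g'_e(s)\, ds, \quad k \in \bZ.
\]
The functions $g'_e$ have disjoint supports. By the Cauchy--Schwarz inequality and (\ref{eq:separated}),
\[
w_e \int (g'_e)^2\, ds \geq \frac{w_e}{\operatorname{Leb}(\Omega_e)} \geq \frac{1}{1 + 2\eps}.
\]
Since $x^\circ$ has zero diagonal, Parseval's identity now yields
\begin{align*}
\sum_{k \in \bZ} | \langle \theta'^k(U'), x^\circ \rangle |^2
&= (1-t)^2 \sum_e \frac{|x^\circ_e|^2}{n}\, w_e \int (g'_e)^2\, ds \\
&\geq \frac{(1-t)^2}{1 + 2\eps} \|x^\circ\|_2^2 \\
&\geq (1 - 8\eps) \|x^\circ\|_2^2.
\end{align*}
The left side is the squared norm of the projection of $x^\circ$ onto $\K(\theta',U')$. Consequently $\dist(x,\K(\theta',U')) \leq \eta + \sqrt{8\eps} \leq 4\sqrt{\eps}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The category argument}
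%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The main result follows at once from Proposition \ref{prop:density}.

\begin{theorem*}
There is an automorphism $\theta$ of $\R$ and a symmetry $U \in \R$ such that $\{1\} \cup \{ \theta^k(U) \mid k \in \bZ \}$ is an orthonormal basis of $L^2(\R)$. In fact, the pairs with this property form a dense $G_\delta$ subset of $\W$.
\end{theorem*}

\begin{proof}
Let $(x_j)$ be a sequence of contractions of trace zero whose span is dense in $L^2_0(\R)$. For $j,l \geq 1$, let
\[
\W_{j,l} = \{ (\theta,U) \in \W \mid \dist(x_j, \K(\theta,U)) < 1/l \}.
\]
Membership in this set is witnessed by a finite linear combination of the $\theta^k(U)$, which depends continuously on the pair. Hence $\W_{j,l}$ is open, and it is dense by Proposition \ref{prop:density}. Since $\W$ is a non-empty Polish space, the intersection of these sets is a dense $G_\delta$. It consists precisely of the pairs with $\K(\theta,U) = L^2_0(\R)$.
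\end{proof}

\begin{rem}
For each $m \geq 1$, the automorphism $\theta^m$ permutes the basis vectors other than $1$ in exactly $m$ orbits. Thus it has Lebesgue spectrum of multiplicity $m$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Flows and absolutely continuous spectra} \label{sec:ac}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \emph{flow} on $\R$ is a continuous homomorphism $\alpha : \bR \to \Aut(\R)$. We will deduce Theorem \ref{thm:ac} from the following result, in which $S = \bR$ is the case of simple Lebesgue spectrum.

\begin{thm} \label{thm:flow}
Let $S \subset \bR$ be a thick Borel set with $S = -S$. There is a flow $\alpha$ on $\R$ whose action on $L^2_0(\R)$ is unitarily equivalent to multiplication by $\chi(ts)$, $t \in \bR$, on $L^2(S,ds)$.
\end{thm}

The only new ingredient is a way of moving all of the frequencies into $S$. We keep the notation of Section \ref{sec:separation}, with $\Gamma = \bR$.

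\begin{lem} \label{lem:push}
Let $S$ be as in Theorem \ref{thm:flow}, let $\rho$ be a continuous, compactly supported probability density on $\bR^n$, and let $\eta > 0$. There is a bounded probability density $\rho'$, vanishing wherever $\rho$ does, such that for every $e$ the density $g'_e$ vanishes outside $S$ and
\[
\int_S (g_e - g'_e)_+\, ds < \eta.
\]
\end{lem}

\begin{proof}
Define $f_k$ on each dyadic interval $I$ of length $2^{-k}$ to be the indicator function of $S \cap I$ multiplied by $\operatorname{Leb}(I)/\operatorname{Leb}(S \cap I)$. Then $f_k$ is locally bounded, vanishes outside $S$, is at least $1$ on $S$, and has mean $1$ on each such interval. By uniform continuity,
\begin{equation} \label{eq:vague}
\int f_k(s) \Phi(s)\, ds \to \int \Phi(s)\, ds
\end{equation}
for every continuous, compactly supported function $\Phi$ with values in a Banach space.

We treat the pairs $e = (i,j)$ with $i < j$ one at a time. At each step we multiply the current density $\tilde\rho$ by $f_k \circ \ell_e$, for a large $k$, and normalize. Thus $\tilde\rho$ is a multiple of $\rho$ times a product of locally bounded functions of the forms $\ell_{e'}$ treated earlier.

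Parametrize the hyperplane $\{\ell_e = s\}$ by the variables other than $\lambda_i$. For $e' \neq e, \bar e$, the form $\ell_{e'}$ becomes a non-zero linear form in these variables plus a multiple of $s$. Translation is continuous in $L^1$, so the restriction of $\tilde\rho$ to the hyperplane depends continuously on $s$ as an element of $L^1(\bR^{n-1})$. The same is therefore true of its image $\Phi_{e'}(s) \in L^1(\bR)$ under $\ell_{e'}$, and of its integral $\tilde g_e(s)$.

Before normalizing, the new density of $\ell_{e'}$ is $\int f_k(s) \Phi_{e'}(s)\, ds$, which converges to $\tilde g_{e'}$ in $L^1$ by (\ref{eq:vague}). The new density of $\ell_e$ is $f_k \tilde g_e$. It vanishes outside $S$, it is at least $\tilde g_e$ on $S$, and its integral tends to $1$. Since $S = -S$, the same statements hold for $\bar e$. Hence for large $k$, this step removes less than $\eta/N$ of mass on $S$ from each of the densities. The result follows by summing over the steps.
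\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Fix an even probability density $\sigma$ on $\bR$ with $\{\sigma > 0\} = S$. Let $\cP$ be the set of pairs $(\alpha,X)$, where $\alpha_t = \Ad \chi(tH)$ for a self-adjoint operator $H$ affiliated with $\R$, and $X \in L^2(\R)$ is self-adjoint with
\begin{equation} \label{eq:spectral}
\langle \alpha_t(X), X \rangle = \widehat{\sigma}(t), \quad t \in \bR.
\end{equation}
This set is non-empty. Indeed, writing $\R = \M_2 \otimes \R$, we can take $H = \diag(\Lambda,0)$, where $\Lambda$ has distribution $\sigma$, and $X = E_{12} + E_{21}$.

The flows on $\R$ form a completely metrizable space under pointwise $2$-norm convergence, uniformly on compact sets of times. Let $\overline{\cP}$ be the closure of $\cP$ in the product of this space with $L^2(\R)$. Every pair in $\overline{\cP}$ satisfies (\ref{eq:spectral}). Since $\sigma\, ds$ has no atom at $0$, the closed span $\K(\alpha,X)$ of the orbit of $X$ lies in $L^2_0(\R)$. By the spectral theorem, it suffices to find a pair with $\K(\alpha,X) = L^2_0(\R)$. By the category argument of Section \ref{sec:main}, it is enough to prove the following.

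\emph{Let $(\alpha,X) \in \cP$, let $F$ be a finite set of contractions, let $x$ be a contraction of trace zero, and let $T \geq 1$ and $0 < \eps < 1$. Then there is $(\alpha',X') \in \cP$ such that}
\[
\|X' - X\|_2, \qquad \dist(x,\K(\alpha',X')), \qquad \max_{y \in F,\ |t| \leq T} \|\alpha'_t(y) - \alpha_t(y)\|_2
\]
\emph{are each at most an absolute constant times $\sqrt{\eps}$.}

Choose a continuous even probability density $\varphi$, supported in $[-\eps/T,\eps/T]$, such that $\psi = \varphi * \varphi$ satisfies $\|\sigma * \psi - \sigma\|_1 < \eps$.

We begin with a matrix model. Let $\eta > 0$. By truncating $H$ and using the Kaplansky density theorem, we can approximate $\chi(tH)$ in the $2$-norm, uniformly for $|t| \leq 1/\eta$, by $\chi(tH_0)$. Here $H_0$ is a self-adjoint element of a matrix subalgebra $\M_m$, and we may assume that its eigenvalues lie in $\gamma\bZ$ for some $\gamma > 0$. We may also assume that $X$, $x$ and the elements of $F$ are as close as we wish to their conditional expectations onto $\M_m$. In a subalgebra $\M_n = \M_m \otimes \M_q \otimes \M_m$, let
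\[
H_1 = H_0 \otimes 1 \otimes 1 + 1 \otimes \diag(\gamma, 2\gamma, \ldots, q\gamma) \otimes 1.
\]
Apart from a subspace whose relative dimension tends to $0$ as $q \to \infty$, every eigenspace of $H_1$ has a basis of the form (\ref{eq:bell}). Hence for large $q$ there is a basis in which $H_1 = \diag(a_1,\ldots,a_n)$ and the expectations of $X$ and $x$ onto $\M_m$ have diagonals of arbitrarily small $2$-norm.

After removing these diagonals and making a small perturbation, we obtain $Y, x_0 \in \M_n$ with zero diagonal, where $Y$ is self-adjoint, $\|Y\|_2 = 1$, and every off-diagonal entry of $Y$ is non-zero. We can arrange that $\|x - x_0\|_2 < \eta$, that
\[
\| \alpha_t(X) - \chi(tH_1) Y \chi(-tH_1) \|_2 < \eta, \quad |t| \leq 1/\eta,
\]
and that the same inequality holds for each $y \in F$ and a contraction $y^\circ \in \M_n$ in place of $X$ and $Y$.

Let $w_e = |Y_e|^2/n$ and $\rho(\lambda) = \prod_i \varphi(\lambda_i - a_i)$. As $\eta \to 0$, the probability measures $\sum_{i \neq j} w_{ij} \delta_{a_i - a_j}$ converge weakly to $\sigma\, ds$, because their Fourier transforms converge pointwise. The total density $G$ is the convolution of this measure with $\psi$. It converges to $\sigma * \psi$ pointwise, and hence in $L^1$ by Scheff\'e's lemma. Fix $\eta < \eps/T$ such that $\|G - \sigma\|_1 < \eps$.

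Now apply Lemma \ref{lem:push}, followed by Proposition \ref{prop:separation}. For probability densities $f$ and $g$ we have $\|f - g\|_1 = 2\int (f - g)_+$. Since $\sigma$ vanishes outside $S$, it follows that the first step increases $\|G - \sigma\|_1$ by an arbitrarily small amount. By part (2) of the proposition, so does the second. We obtain a density $\rho'$ with $\|G' - \sigma\|_1 < \eps$, and pairwise disjoint sets $\Omega_e \subset S$ such that $\ell_e \in \Omega_e$ almost surely under $\rho'$. Let $p$ be the bounded function equal to $(x_0)_e / Y_e$ on $\Omega_e$ and to $0$ elsewhere.

For $0 < b < \eps$, let $\rho''$ be the sum of $(1-b)\rho'$ and $b$ times the standard Gaussian density. Then $G''$ is strictly positive and $\|G'' - \sigma\|_1 < 3\eps$. Choose commuting self-adjoint operators $\Lambda_1,\ldots,\Lambda_n$ affiliated with $\M_n' \cap \R$ with joint distribution $\rho''$. Let
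\[
H' = \sum_i E_{ii} \otimes \Lambda_i \quad \text{and} \quad \alpha'_t = \Ad \chi(tH').
\]
The formula
\[
Jf = \sum_{i \neq j} Y_{ij} E_{ij} \otimes f(\Lambda_i - \Lambda_j)
\]
defines an isometry $J : L^2(G''ds) \to L^2(\R)$ that intertwines multiplication by $\chi(ts)$ with $\alpha'_t$.

Let $X' = J(\sqrt{\sigma/G''})$. Since $\sigma/G''$ is even, $X'$ is self-adjoint, and it satisfies (\ref{eq:spectral}) for $\alpha'$. Thus $(\alpha',X') \in \cP$. Since $J1 = Y$,
\[
\|X' - Y\|_2^2 = \int \big( \sqrt{\sigma} - \sqrt{G''} \big)^2\, ds \leq \|\sigma - G''\|_1 < 3\eps.
\]
Moreover, $\|\chi(tH') - \chi(tH_1)\|_2 \leq 2\pi\eps + 2\sqrt{\eps}$ for $|t| \leq T$. These inequalities give the required bounds on $X' - X$ and on $\alpha'_t(y) - \alpha_t(y)$.

Finally, $\K(\alpha',X')$ is the image under $J$ of the functions that vanish outside $S$, so it contains $Jp$. With probability at least $1 - b$ we have $\ell_e \in \Omega_e$ for every $e$, and on this event $Jp$ is equal to $x_0$. Therefore
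\[
\|Jp - x_0\|_2 \leq \sqrt{b}\, \big( \|p\|_\infty + \|x_0\|_2 \big).
\]
Neither $p$ nor $x_0$ depends on $b$, so for small $b$ we obtain $\dist(x,\K(\alpha',X')) < 2\eps$.
\end{proof}

We can now describe the absolutely continuous spectra of single automorphisms. For the necessity we use the fact that the spectrum of an ergodic automorphism is a group (cf.\ St{\o}rmer \cite{S1974}), which we prove in the case at hand.

\begin{theorem**}
Let $V$ be a unitary operator on a non-zero separable Hilbert space, with absolutely continuous spectrum and multiplicity function $m$. Then $V$ is unitarily equivalent to the operator induced on $L^2_0(\R)$ by an automorphism of $\R$ if and only if $m(-s) = m(s)$ almost everywhere and $\{m > 0\}$ is thick.
\end{theorem**}

\begin{proof}
Suppose that $m$ has these properties, and let $A = \{ s \in (0,1/2) \mid m(s) > 0 \}$. We can partition $A$ into Borel sets $A_j$, $j \in \bZ$, each of which meets every subinterval of $(0,1/2)$ in positive measure. To do so, enumerate the pairs consisting of an index $j$ and a rational subinterval $I$. For each pair, assign to $A_j$ a compact nowhere dense subset of $A \cap I$ of positive measure that is disjoint from the finitely many sets already chosen. Add the remainder of $A$ to $A_0$. Let
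\[
S_+ = \{ s + j + k \mid j \in \bZ,\ s \in A_j,\ k \in \bZ,\ 0 \leq k < m(s) \}
\]
and $S = S_+ \cup (-S_+)$. Then $S$ is thick and symmetric, and for almost every $s$ it meets $s + \bZ$ in exactly $m(s)$ points. If $\alpha$ is the flow given by Theorem \ref{thm:flow}, then $\alpha_1$ acts on $L^2_0(\R)$ as multiplication by $\chi(s)$ on $L^2(S)$. This operator has absolutely continuous spectrum with multiplicity function $m$.

Conversely, suppose that $V$ is induced by $\theta \in \Aut(\R)$. The antiunitary $x \mapsto x^*$ commutes with $\theta$, so $m$ is even. Let $\Sigma \subset \bT$ be the spectrum of $\theta$ on $L^2(\R)$, and let $I$ and $I'$ be closed arcs whose interiors meet $\Sigma$. By applying operators of the form $\sum_k f(k)\theta^k$, with $f \in \ell^1(\bZ)$, to elements of $\R$, we obtain non-zero $x,y \in \R$ with spectrum contained in $I$ and $I'$ respectively. By the Riemann--Lebesgue lemma,
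\[
\| x \theta^k(y) \|_2^2 = \tau(x^*x\, \theta^k(yy^*)) \to \|x\|_2^2 \|y\|_2^2 > 0.
\]
The spectrum of $x\theta^k(y)$ is contained in $I + I'$ (see \cite{A1974}), so $I + I'$ meets $\Sigma$. It follows that the closed set $\Sigma$ is closed under addition. It is infinite, so $\Sigma = \bT$. Hence the spectrum of $V$ is the whole circle, which means that $\{m > 0\}$ is thick.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
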